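\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\AI}{\mathrm{AI}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\wt}{\widetilde}
\newcommand{\bs}{\backslash}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
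\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Totally real quintic fields]{On Automorphic Induction from Totally Real Quintic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove automorphic induction of Hecke characters, and base change for $\GL_2$ and $\GL_3$, for every totally real field of degree $5$. This gives the strong Artin conjecture for the irreducible representations of dimension $4$ and $5$ of totally real $A_5$-extensions of $\BQ$, and the existence of Maass forms of icosahedral type. The main step is a converse theorem for $\GL_5$ in which one twists only by holomorphic modular forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be a number field of degree $n$, and let $\BA$ be the ring of ad\`eles of $\BQ$. If $\chi$ is a unitary Hecke character of $E$, we may induce its local components to the local Weil groups of $\BQ$ and apply the local Langlands correspondence \cite{HT01,H00}. The result is an irreducible admissible representation $\AI(\chi)$ of $\GL_n(\BA)$. Likewise, if $\tau$ is a unitary cuspidal representation of $\GL_m(\BA)$, restriction of its local parameters defines a representation $\tau_E$ of $\GL_m(\BA_E)$. We use the word \emph{isobaric} for an isobaric sum of unitary cuspidal automorphic representations. The following is a basic case of Langlands functoriality.

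\begin{conj}\label{conj}
The representations $\AI(\chi)$ and $\tau_E$ are isobaric.
\end{conj}

For towers of cyclic extensions this is due to Langlands \cite{L80} and to Arthur and Clozel \cite{AC89}. Jacquet, Piatetski-Shapiro and Shalika used converse theorems to treat non-normal cubic fields, for $\AI(\chi)$ and for $m=2$ \cite{JPSS79,JPSS81}.

When the Galois closure of $E$ is not solvable, the known cases rest on modularity lifting theorems, and so concern forms which have Galois representations. Dieulefait proved base change for holomorphic newforms to all totally real fields \cite{D15}; see also \cite{CNT23}. Kim \cite{K04} obtained examples of quintic automorphic induction from odd icosahedral representations, all of which are modular \cite{KW09}. Calegari \cite{C13} treated certain $S_5$-extensions in which complex conjugation is $(12)(34)$. These methods do not reach general Maass forms, or Artin representations on which complex conjugation acts trivially. Getz \cite{G12} has proposed conjectural trace identities which would do so.

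Our main result is the following.

\begin{thm}\label{main}
Let $E$ be a totally real field of degree $5$. Then $\AI(\chi)$ is isobaric for every unitary Hecke character $\chi$ of $E$, and $\tau_E$ is isobaric for every unitary cuspidal representation $\tau$ of $\GL_2(\BA)$ or $\GL_3(\BA)$.
\end{thm}

The Galois closure of $E$ may have group $A_5$ or $S_5$, and $\tau$ may come from any Maass form. We give two applications to Artin representations.

\begin{thm}\label{artin}
Let $L/\BQ$ be a totally real Galois extension with group $A_5$ or $S_5$. Let $r$ be an irreducible representation of $\Gal(L/\BQ)$ of dimension $4$, or of dimension $5$ if the group is $A_5$. Then there is a cuspidal automorphic representation which corresponds to $r$ at every place.
\end{thm}

\begin{thm}\label{icos}
Let $\rho:\Gal(\overline{\BQ}/\BQ)\to\GL_2(\BC)$ be an even representation with projective image $A_5$. There is a cuspidal representation $\pi$ of $\GL_2(\BA)$, with central character $\det\rho$, such that $\pi_\infty$ corresponds to $\rho$ at the real place, and such that the following hold for almost all primes $p$.
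\begin{enumerate}
\item If the image of $\Fr_p$ in $A_5$ does not have order $5$, then the Satake parameter of $\pi_p$ is $\rho(\Fr_p)$.
\item If it has order $5$, write $\rho(\Fr_p)\sim z\,\diag(\zeta,\zeta^{-1})$ with $\zeta^5=1$. Then the Satake parameter of $\pi_p$ is $z\,\diag(\zeta^j,\zeta^{-j})$, with $j=1$ or $j=2$.
\end{enumerate}
\end{thm}

Thus $\pi$ is generated by a Maass cusp form of eigenvalue $1/4$ and of icosahedral type. Such forms are studied in \cite{B17}; to our knowledge, none was known to exist. Theorem \ref{icos} falls short of the strong Artin conjecture for $\rho$, because we do not show that $j$ is independent of $p$. The ambiguity disappears in $\Sym^3\pi$ and $\Sym^4\pi$, which match $\Sym^3\rho$ and $\Sym^4\rho$ at almost all primes.

The natural route to Theorem \ref{main} is a converse theorem for $\GL_5$. The theorem of Cogdell and Piatetski-Shapiro \cite{CPS99} requires twists by $\GL_1$, $\GL_2$ and $\GL_3$. Jacquet's conjecture \cite[Section 8]{CPS99}, whose local form was proved by Jacquet and Liu \cite{JL18} and by Chai \cite{Ch19}, removes the twists by $\GL_3$. Even this is not enough for our purpose, since it still asks for twists by Maass forms. Among the twists by $\GL_2$, Dieulefait's theorem controls only the holomorphic ones. We show that these suffice. As usual, an $L$-function is called \emph{nice} if it and its dual are entire, bounded in vertical strips, and related by the standard functional equation.

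\begin{thm}\label{conv}
Let $\Pi=\otimes_v\Pi_v$ be an irreducible admissible representation of $\GL_5(\BA)$ whose central character is trivial on $\BQ^\times$. Assume that every $\Pi_v$ is unitary and generic, that $\Pi_\infty$ is induced from a unitary character of the Borel subgroup, and that $\Pi_{p_0}$ is supercuspidal for some prime $p_0$. Suppose that $L(s,\Pi)$ is nice, and that there is $k_0\geq2$ such that $L(s,\Pi\times\tau)$ is nice whenever $\tau$ is attached to a holomorphic newform of weight at least $k_0$. Then $\Pi$ is cuspidal automorphic.
\end{thm}

Here is the idea. Summing the Whittaker functional of $\Pi$ over a mirabolic subgroup attaches a functional on $\Pi$ to each rational line and each rational hyperplane in $\BQ^5$. Automorphy amounts to the equality of all these functionals. The twists by $\GL_2$ control certain Fourier coefficients of their differences. We test on archimedean vectors which oscillate at a large frequency $T$. For suitable directions of oscillation, only the discrete series of $\GL_2(\BR)$ contributes to these coefficients, up to $O(T^{-\infty})$. The identity
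\[
(1+z^3)(1+z+z^2)=(1+z+z^2+z^3+z^4)+z^5,
\]
together with the fact that $1+z+z^2$ and the quartic have no real roots, provides enough such directions. We obtain an approximate automorphic form, and the discreteness of the cuspidal spectrum then gives an exact one.

Several ingredients are borrowed. The functionals, their relation to Rankin--Selberg integrals, and the use of weak approximation come from \cite{CPS94,CPS99}. The way in which Fourier expansion lets the twists by $\GL_2$ replace those by $\GL_3$ is modelled on the local argument of \cite{JL18}. The oscillating vectors are a simple instance of the microlocalized vectors of Nelson and Venkatesh \cite{NV21}.

Section 2 contains the preliminaries. In Section 3 we deduce Theorem \ref{main} from Theorem \ref{conv}, and in Section 4 we prove Theorems \ref{artin} and \ref{icos}. Section 5 reduces Theorem \ref{conv} to Proposition \ref{key}, which is proved in Section 6.

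\section{Whittaker functionals and Rankin--Selberg convolution}

We first state the results that we quote, and then set up the functionals used in the proof of Theorem \ref{conv}.

\subsection{Criteria for automorphy}

Let $\sigma,\sigma'$ be unitary cuspidal representations of general linear groups. The function $L(s,\sigma\times\sigma')$ is nice if the ranks differ \cite{JPSS83,GS01}. The partial $L$-function $L^S(s,\sigma\times\sigma')$ does not vanish for $\mathrm{Re}(s)\geq1$. At $s=1$ it has a simple pole if $\sigma'\cong\wt\sigma$, and is holomorphic otherwise. The cuspidal summands of an isobaric representation are determined by almost all of its local components. For these facts see \cite{JS81,S81}. By the inductivity of local factors,
\begin{equation}\label{ind}
L(s,\AI(\chi)\times\tau)=L(s,\tau_E\otimes\chi),
\end{equation}
and the global $\epsilon$-factors of the two sides agree.

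\begin{thm}[\cite{CPS99}; see {\cite[Theorem 1 and Section 3]{CPS02}}]\label{cps}
Let $F$ be a number field and $n\geq3$. Let $\Sigma$ be an irreducible admissible representation of $\GL_n(\BA_F)$ with automorphic central character, whose $L$-function converges in a half plane. Fix a finite set $S$ of finite places and a Hecke character $\eta$. Suppose that $L(s,\Sigma\times(\tau\otimes\eta))$ is nice for all cuspidal $\tau$ of rank at most $n-2$ which are unramified at $S$. Then some automorphic representation agrees with $\Sigma$ at all places outside $S$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.2]{D15}}]\label{dieu}
Let $\tau$ be attached to a holomorphic newform of weight at least $2$ and of any level, and let $E$ be totally real. Then $\tau_E$ is cuspidal automorphic.
\end{thm}

In \cite{D15} the conclusion is that the $\ell$-adic representations of the newform, restricted to $E$, are those of a Hilbert newform. Local--global compatibility \cite{Ca86,T89}, for two values of $\ell$, gives the form stated here.

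\begin{lem}\label{isob}
Let $\Sigma$ be an irreducible admissible representation of $\GL_n(\BA_F)$ with unitary automorphic central character and Satake parameters $A_v$. Assume that
\begin{equation}\label{rsconv}
\sum_v\sum_{j\geq1}\frac{|\tr A_v^j|^2}{j\,q_v^{js}}<\infty\qquad\text{for }s>1.
\end{equation}
Suppose that there are two distinct places $v_1,v_2$ and automorphic representations $\Sigma_1,\Sigma_2$ such that $\Sigma_i$ agrees with $\Sigma$ outside $v_i$. Then $\Sigma$ is isobaric.
\end{lem}

\begin{proof}
By \cite{L79}, $\Sigma_i$ is a constituent of a representation induced from $\otimes_j\,\sigma_j|\det|^{e_j}$, with $\sigma_j$ unitary cuspidal and $e_j$ real. By \cite{JS81} the inducing data are the same for $i=1,2$. The series \eqref{rsconv} is the logarithm of $\prod_{j,l}L^S(s+e_j+e_l,\sigma_j\times\wt\sigma_l)$, which has a pole at $s=1-2\min_je_j$. Hence all $e_j\geq0$, and so all $e_j=0$ because the central character is unitary. The induced representation is then irreducible \cite{Be84,V86}. Thus $\Sigma_1\cong\Sigma_2$ is isobaric and agrees with $\Sigma$ everywhere.
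\end{proof}

\subsection{Whittaker functionals}

Let $G=\GL_5$ act on the space $V=\BQ^5$ of column vectors, with basis $e_1,\dots,e_5$ and dual basis $e_1^*,\dots,e_5^*$. Let $B_m$ be the upper triangular subgroup of $\GL_m$ and $N_m$ its unipotent radical. Let $\psi$ be the character of $\BQ\bs\BA$ with $\psi_\infty(x)=e^{2\pi ix}$, and put $\psi(n)=\psi(\sum n_{i,i+1})$ for $n\in N_m(\BA)$. For a unipotent group $U$ we give $[U]=U(\BQ)\bs U(\BA)$ volume $1$.

For $g\in G(\BQ_v)$ let $\|g\|$ be the largest absolute value of an entry of $g^{\pm1}$. For $g\in G(\BA_f)$ put $\|g\|=\prod_p\|g_p\|$. The \emph{height} of a rational vector or matrix is the largest absolute value of a numerator or denominator of its entries.

For the rest of this section $\Pi$ is as in Theorem \ref{conv}. After a twist we may assume that its central character is trivial on $\BR_+$. We realize $\Pi$ on $\Pi_\infty\otimes\Pi_f$, where $\Pi_\infty$ is the space of smooth vectors, and write $g\xi$ for $\Pi(g)\xi$. The letter $\CS$ denotes a continuous seminorm on $\Pi_\infty$, and $C$ a constant. Both may change from line to line and may depend on a fixed vector $\xi_f\in\Pi_f$. Recall that $\Pi_\infty$ has moderate growth: given $\CS$, we have $\CS(g\eta)\leq\|g\|^C\CS'(\eta)$ for some $C$ and $\CS'$.

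Let $W=W_\infty\otimes W_f$ be a nonzero $\psi$-Whittaker functional on $\Pi$. We use the following form of the gauge estimate. There is $C$ such that, for every $k$ and a suitable $\CS$,
\begin{equation}\label{gauge}
|W(a\kappa(\eta\otimes g\xi_f))|\leq\|g\|^C\,\CS(\eta)\prod_{i=1}^4\Phi(a_i/a_{i+1})
\end{equation}
for all diagonal $a\in G(\BA)$, all $\kappa$ in the standard maximal compact subgroup, and all $g\in G(\BA_f)$. Here
\[
\Phi(x)=|x|^{-C}(1+|x_\infty|)^{-k}\,\mathbf 1_{\widehat\BZ}(Mx_f),
\]
and $M=M(g)$ is a positive integer with $M\ll\|g\|^2$. For $g=1$ see \cite{JPSS79,CPS94,J09}. The general case follows by applying the Iwasawa decomposition to $\kappa_fg$.

As in \cite{CPS94}, the series
\[
\ell^+(\xi)=\sum_{\gamma}W(\diag(1,\gamma)\xi),\qquad
\ell^-(\xi)=\sum_{\gamma}W(\diag(\gamma,1)\xi),
\]
over $\gamma\in N_4(\BQ)\bs\GL_4(\BQ)$, converge absolutely and are continuous in the archimedean variable. The first is invariant under the stabilizer in $G(\BQ)$ of the line $\BQ e_1$, and the second under that of $\BQ e_5^*$. For nonzero $x\in V$ and $\lambda\in V^*$ we may therefore define
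\[
\ell_x(\xi)=\ell^+(\gamma\xi)\ \text{ if }\gamma x=e_1,\qquad
\ell_\lambda(\xi)=\ell^-(\gamma\xi)\ \text{ if }\lambda=e_5^*\gamma,
\]
with $\gamma\in G(\BQ)$. These depend only on the lines through $x$ and $\lambda$. For $\gamma\in G(\BQ)$,
\begin{equation}\label{equiv}
\ell_x(\gamma\xi)=\ell_{\gamma^{-1}x}(\xi),\qquad\ell_\lambda(\gamma\xi)=\ell_{\lambda\gamma}(\xi).
\end{equation}
Integrating one row at a time gives
\begin{equation}\label{whit}
\int_{[N_5]}\ell_{e_1}(n\xi)\psi(n)^{-1}dn=W(\xi).
\end{equation}

Any $g\in G(\BA_f)$ can be written $b_f\kappa$, with $\kappa\in G(\widehat\BZ)$ and with $b\in B_5(\BQ)$ of height $\ll\|g\|^C$. Then $\ell^\pm(\eta\otimes g\xi_f)=\ell^\pm(b_\infty^{-1}\eta\otimes\kappa\xi_f)$, and $\kappa\xi_f$ lies in a finite set. Hence
\begin{equation}\label{mod}
|\ell^\pm(\eta\otimes g\xi_f)|\leq\|g\|^C\,\CS(\eta).
\end{equation}

\subsection{Rankin--Selberg convolution}

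Let $Y$ be the unipotent radical of the standard parabolic subgroup of type $(1,1,3)$, and let $\psi_Y(u)=\psi(u_{12}+u_{23})$. Define
\[
\Delta(\xi)=\int_{[Y]}(\ell_{e_3^*}-\ell_{e_1})(u\xi)\,\psi_Y(u)^{-1}du,\qquad
\Delta_\xi(h)=\Delta(\diag(I_3,h)\xi).
\]
By \eqref{equiv}, $\Delta_\xi$ is a function on $\GL_2(\BQ)\bs\GL_2(\BA)$. We restrict it to $\GL_2(\BA)^1=\{h:|\det h|=1\}$. Part (2) of the next lemma is the usual first step in a converse theorem \cite{CPS94,CPS99}.

\begin{lem}\label{rs}
\leavevmode
\begin{enumerate}
\item For $\xi=\eta\otimes g\xi_f$ and $h\in\GL_2(\BA)^1$ we have $|\Delta_\xi(h)|\leq\|g\|^C\CS(\eta)$.
\item The function $\Delta_\xi$ is orthogonal in $L^2(\GL_2(\BQ)\bs\GL_2(\BA)^1)$ to every cuspidal representation whose real component is a discrete series of weight at least $k_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\Delta_\xi=F_2-F_1$, where $F_1$ comes from $\ell_{e_1}$ and $F_2$ from $\ell_{e_3^*}$. Integrating over the first two rows gives
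\[
F_1(h)=\sum_{\gamma\in N_2(\BQ)\bs\GL_2(\BQ)}W(\diag(I_3,\gamma h)\xi).
\]
Put $w=\left(\begin{smallmatrix}0&I_2\\I_3&0\end{smallmatrix}\right)$, so that $\ell_{e_3^*}(\xi)=\ell^-(w\xi)$. For $j=4,5$, exchange the root $(2,j)$ with $(j,3)$, and then $(1,j)$ with $(j,2)$, as in \cite[Lemma 7.1]{GRS11}. This is allowed because all these root subgroups fix $e_3^*$. It replaces $Y$ by $w^{-1}Y'w$, where $Y'$ is the unipotent radical of type $(3,1,1)$, at the cost of an integration over the roots $(1,j)$ and $(2,j)$. Integrating $\ell^-$ over the last two columns, we get
\[
F_2(h)=|\det h|^{-2}\sum_{\gamma\in N_2(\BQ)\bs\GL_2(\BQ)}\int_{M_2(\BA)}
W\left(\begin{pmatrix}\gamma h&0&0\\X&I_2&0\\0&0&1\end{pmatrix}w\xi\right)dX.
\]

(1) Let $X_1,X_2$ be the rows of $X$, and take $\gamma=1$. Apply to $w\xi$ the unipotent matrix with $z\in\BA^2$ in the first two rows of the fifth column. This multiplies the integrand by $\psi(X_2z)$. If we absorb $X_2$ into the vector and use the fourth column, the factor is $\psi(X_1z)$. At the finite places, these two relations confine $X_2$, and then $X_1$, to $M'^{-1}\widehat\BZ^2$ with $M'\ll\|g\|^C$. At the real place, their derivatives give arbitrary polynomial decay in $X_1$ and in $X_2$. We choose the rate in $X_1$ first, and then the rate in $X_2$, large enough to overcome the moderate growth.

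Let $\diag(a_1,a_2)$ be the diagonal part of $h$ in the Iwasawa decomposition. By \eqref{gauge}, the term $\gamma=1$ of $F_1$ or $F_2$ is at most
\[
\|g\|^C\,\CS(\eta)\,\Phi(a_1/a_2)\,\Phi(b),
\]
where $b=a_1^{-1}$ or $b=a_2$ respectively, and now $M\ll\|g\|^C$. Put $y(h)=|a_1/a_2|$, so that $|b|=y(h)^{-1/2}$ in both cases. For an id\`ele $x$ and $k\geq2$,
\[
\sum_{t\in\BQ^\times}\Phi(tx)\ll M^k|x|^{-C}\min(|x|^{-1},|x|^{-k}).
\]
So for a fixed large $k$, the sum over diagonal $\gamma$ is at most a constant times $\|g\|^C\CS(\eta)\min(y(h),y(h)^{-1})^2$. Finally, the sum of $\min(y(\gamma h),y(\gamma h)^{-1})^2$ over $\gamma\in B_2(\BQ)\bs\GL_2(\BQ)$ is a bounded function of $h$.

(2) Let $\varphi$ be a cusp form in such a representation $\tau$, with $\psi^{-1}$-Whittaker function $W'$. Put $W_1(g)=W(gw\xi)$. The integrals
\[
\int_{\GL_2(\BQ)\bs\GL_2(\BA)}F_i(h)\varphi(h)|\det h|^{s+1/2}dh
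\]
unfold to the zeta integrals of \cite{JPSS83}. In the notation of \cite[Section 2.2]{JL18}, we get $\Psi(s,W_1,W';2)$ for $i=2$ and $\mathrm{Re}(s)\gg0$. We get $\Psi(1-s,\rho(\omega_{5,2})\wt{W_1},\wt{W'};0)$ for $i=1$ and $\mathrm{Re}(s)\ll0$. By the local functional equations \cite{JPSS83,J09} and the niceness of $L(s,\Pi\times\tau)$, the two continue to the same entire function, bounded in vertical strips. By Mellin inversion, $F_1\varphi$ and $F_2\varphi$ have the same integral over $\GL_2(\BQ)\bs\GL_2(\BA)^1$. The class of $\tau$ under consideration is stable under complex conjugation, so (2) follows.
\end{proof}

\section{Proof of Theorem \ref{main}}

In this section we assume Theorem \ref{conv}. Let $E$ be a totally real field of degree $5$. A transitive subgroup of $S_5$ contains a $5$-cycle, so infinitely many primes are inert in $E$. We call a Hecke character $\chi$ of $E$ \emph{regular} if, for some inert prime $q$, the component $\chi_q$ is not invariant under $\Gal(E_q/\BQ_q)$.

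\begin{lem}\label{reg}
If $\chi$ is unitary and regular, then $\AI(\chi)$ is cuspidal automorphic.
\end{lem}

\begin{proof}
Put $\Pi=\AI(\chi)$. Its local components are tempered, and its central character is automorphic. Since $E$ is totally real, $\Pi_\infty$ is induced from a unitary character of the Borel subgroup. The parameter of $\Pi_q$ is irreducible, so $\Pi_q$ is supercuspidal. The function $L(s,\Pi)=L(s,\chi)$ is nice because $\chi$ is ramified at $q$. If $\tau$ is attached to a holomorphic newform of weight at least $2$, then $L(s,\Pi\times\tau)$ is nice by \eqref{ind} and Theorem \ref{dieu}. Now apply Theorem \ref{conv}.
\end{proof}

\begin{prop}\label{bc}
If $\tau$ is a unitary cuspidal representation of $\GL_m(\BA)$ with $m\leq3$, then $\tau_E$ is isobaric.
\end{prop}

\begin{proof}
The case $m=1$ is clear. Put $\Sigma=\tau_E$ if $m=3$. If $m=2$, put $\Sigma=\tau_E\boxplus|\cdot|^{it}$ with $t$ real, the sum being formed place by place. The series \eqref{rsconv} for $\tau_E$ is at most $5$ times the one for $\tau$, which converges for $s>1$ \cite{JS81}. So $\Sigma$ satisfies \eqref{rsconv}.

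Fix an inert prime $q$. Choose a unitary Hecke character $\eta$ of $E$ whose restriction to the units at $q$ is not Galois invariant. If $\chi$ is unramified at $q$, then $\chi\eta$ is regular and ramified at $q$. By Lemma \ref{reg} and \eqref{ind}, $L(s,\tau_E\otimes\chi\eta)$ is a Rankin--Selberg $L$-function for $\GL_5\times\GL_m$. Hence $L(s,\Sigma\otimes\chi\eta)$ is nice. By Theorem \ref{cps} for $\GL_3$ over $E$, some automorphic representation agrees with $\Sigma$ outside $q$. Using two inert primes and Lemma \ref{isob}, we see that $\Sigma$ is isobaric.

It remains to remove the extra character when $m=2$. Let $\Sigma_t$ denote the isobaric representation $\tau_E\boxplus|\cdot|^{it}$. Then $\Sigma_0\boxplus|\cdot|^{i}$ and $\Sigma_1\boxplus\mathbf 1$ have the same local components, hence the same cuspidal summands. So the trivial character $\mathbf 1$ is a summand of $\Sigma_0$. The sum of the other summands has the local parameters of $\tau_E$.
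\end{proof}

\textbf{Proof of Theorem \ref{main}}.
In view of Proposition \ref{bc}, we have only to treat $\AI(\chi)$ for an arbitrary unitary $\chi$. Choose a prime $q$ which is unramified in $E$ and above which $\chi$ is unramified. Let $\eta$ be a Dirichlet character ramified at $q$, and let $\tau$ be unitary cuspidal of rank at most $3$ and unramified at $q$. By Proposition \ref{bc}, $\tau_E=\boxplus_j\sigma_j$ with $\sigma_j$ unitary cuspidal and unramified above $q$. By \eqref{ind},
\[
L(s,\AI(\chi)\times(\tau\otimes\eta))=\prod_jL(s,\sigma_j\otimes\chi\eta_E).
\]
Each factor is nice, because any character among the $\sigma_j\otimes\chi\eta_E$ is ramified above $q$. By Theorem \ref{cps} for $\GL_5$ over $\BQ$, some automorphic representation agrees with $\AI(\chi)$ outside $q$. The Satake parameters of $\AI(\chi)$ are unitary, so \eqref{rsconv} holds. Two choices of $q$ and Lemma \ref{isob} complete the proof. \qed

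\section{Proof of Theorems \ref{artin} and \ref{icos}}

We use the following consequence of Brauer's theorem. For a unitary representation of a global Weil group, the order of the pole of the partial $L$-function at $s=1$ is the multiplicity of the trivial representation.

\textbf{Proof of Theorem \ref{artin}}.
Let $E$ be a quintic subfield of $L$. The representation induced from the trivial character of $E$ is $\mathbf 1\oplus r_4$, with $r_4$ irreducible. Since $\zeta_E$ has a pole at $s=1$, the trivial character is a summand of the isobaric representation $\AI(\mathbf 1)$. Removing it, we get an isobaric representation $\pi_4$ which corresponds to $r_4$ at every place. The only other irreducible representation of dimension $4$ is the twist of $r_4$ by the sign character of $S_5$. The irreducible representation of $A_5$ of dimension $5$ is induced from a cubic character of $A_4$, so Theorem \ref{main} applies to it directly. In each case $L^S(s,r\otimes\wt r)$ has a simple pole at $s=1$, so the isobaric representation is cuspidal. \qed

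\textbf{Proof of Theorem \ref{icos}}.
Let $L$ be the field cut out by the projective representation. It is totally real because $\rho$ is even. Let $E$ be the fixed field of $A_4$, and let $\pi_4$ be as above. We have $\wedge^2r_4=r\oplus r'$, where $r=\Ad\,\rho$ and $r'$ are the two irreducible representations of $A_5$ of dimension $3$. Their characters agree except on the elements of order $5$.

\textbf{First step.} By Kim's theorem \cite{K03}, there is an isobaric representation of $\GL_6(\BA)$ which matches $\wedge^2\pi_4$, hence $r\oplus r'$, at almost all primes. Its Rankin--Selberg $L$-function with its dual has a double pole at $s=1$. So it is $\Sigma_1\boxplus\Sigma_2$, with $\Sigma_1,\Sigma_2$ distinct and cuspidal. The function
\[
L^S(s,\Sym^2(r\oplus r'))=L^S(s,\Sigma_1,\Sym^2)\,L^S(s,\Sigma_2,\Sym^2)\,L^S(s,\Sigma_1\times\Sigma_2)
\]
also has a double pole at $s=1$. By \cite{S97}, $L^S(s,\Sigma_i,\Sym^2)$ has at most a simple pole there, and only if $\Sigma_i$ is self-dual. If the third factor had a pole, then neither $\Sigma_i$ would be self-dual, and the pole of the product would be at most simple. So the first two factors both have a pole.

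If some $\Sigma_i$ had rank $1$ or $2$, it would be a character or dihedral \cite{GJ78}. It would then correspond to a representation $\vartheta$ of the Weil group of dimension at most $2$, and $L^S(s,(r\oplus r')\otimes\wt\vartheta)$ would have a pole at $s=1$. This is impossible. So both $\Sigma_i$ are self-dual of rank $3$.

By \cite{R14}, $\Sigma_i=\Ad(\pi_i)\otimes\nu_i$, with $\pi_i$ unitary cuspidal on $\GL_2$ and $\nu_i^2=1$. Taking determinants gives $\nu_1=\nu_2$. If $\nu_1(p)=-1$, then $-1$ is an eigenvalue of $(r\oplus r')(\Fr_p)$, so $\Fr_p$ has order $2$ in $A_5$. Such primes have density $1/4$, so $\nu_1=1$.

The Satake parameter of $\Ad(\pi_1)$ has the form $\diag(a,1,a^{-1})$. Comparing eigenvalues, we find that for almost all $p$ it is $r(\Fr_p)$ or $r'(\Fr_p)$. The primes for which these differ are inert in $E$, and there both have trivial fifth power. Hence the isobaric representation $\pi_{1,E}$ has the same adjoint Satake parameters as $\rho|_E$ almost everywhere. Since $r|_E$ is irreducible, $\pi_{1,E}$ is cuspidal.

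\textbf{Second step.} The restriction $\rho|_E$ is tetrahedral, so it corresponds to a cuspidal representation $\sigma$ \cite{L80}. By \cite[Theorem 4.1.2]{R00}, $\pi_{1,E}\cong\sigma\otimes\mu$ for a Hecke character $\mu$ of $E$. We show that $\mu$ comes from $\BQ$.

We have $\mu^2=\alpha_E$, where $\alpha=\omega_{\pi_1}/\det\rho$. Let $\nu$ be the restriction of $\mu$ to $\BA^\times$. Put $\alpha'=\nu\alpha^{-2}$ and
\[
\mu'=\mu/\alpha'_E=\mu^5/\nu_E.
\]
For almost all $p$ which split completely in $L$, the matrix $\rho(\Fr_p)$ is scalar and the Satake parameter of $\pi_{1,p}$ is $\mu(\fp)\rho(\Fr_p)$ for each $\fp\mid p$. So $\mu(\fp)$ is independent of $\fp$. Thus $\nu(p)=\mu(\fp)^5$ and $\mu'(\fp)=1$. It follows that $\mu'$ is trivial on the norms from $L$, so it is a character of $\Gal(L/E)=A_4$.

Now $\mu'^2=(\alpha\alpha'^{-2})_E$. So $\alpha\alpha'^{-2}$ is a character of $A_5$, and is therefore trivial. Hence $\mu'^2=1$, and so $\mu'=1$. The representation $\pi=\pi_1\otimes\alpha'^{-1}$ has central character $\det\rho$ and satisfies $\pi_E\cong\sigma$.

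The field $E$ has a real place, and an element of $A_5$ not of order $5$ has a fixed point. This gives the assertion about $\pi_\infty$, and (1). In case (2), the Satake parameter of $\pi_p$ has determinant $z^2$, has fifth power $z^5I_2$, and is not scalar. This gives (2). \qed

\section{Proof of Theorem \ref{conv}}

We return to the notation of Sections 2.2 and 2.3. From now on $T$ tends to infinity through an infinite set of positive integers. A \emph{family} is an object depending on $T$; we omit $T$ from the notation. A family of numbers is \emph{negligible} if it is $O(T^{-n})$ for every $n$. A family of rational vectors or matrices is \emph{polynomial} if its height is $T^{O(1)}$. A family of subspaces is polynomial if it has a polynomial basis. Limits of rational objects are taken in the real topology.

Let $\fg=\mathfrak{gl}_5(\BR)$. Define $\beta\in\fg$ by $\beta e_i=e_{i+1}$ for $i\leq4$ and $\beta e_5=0$. For $X\in\fg$ put
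\[
X^\circ=X-2\pi iT\tr(\beta X),
\]
an element of the complex enveloping algebra.

\begin{defn}\label{test}
A family $\eta\in\Pi_\infty$ is \emph{localized} if for each $\CS$ there is $C$ such that
\begin{equation}\label{loc}
\CS(X_1^\circ\cdots X_n^\circ\,\eta)\ll T^{C+n/2}
\end{equation}
for all $n\geq0$ and all $X_1,\dots,X_n\in\fg$. The implied constant may depend on $n$ and the $X_i$, but $C$ may not. A family $g\in G(\BA)$ is \emph{small} if $g_\infty=1+O(T^{-1})$ and $\|g_f\|\leq T^{O(1)}$. A \emph{test family} is a family $\eta\otimes g\xi_f$, with $\eta$ localized, $\xi_f\in\Pi_f$ fixed, and $g\in G(\BA_f)$ small. A family of functionals is \emph{negligible} if its value on every test family is negligible.
\end{defn}

By multilinearity, \eqref{loc} also holds for bounded families $X_i$. Test families are stable under bounded families in $\fg$. They are also stable under small families $g$, because $X^\circ g_\infty=g_\infty\big((g_\infty^{-1}Xg_\infty)^\circ+O(1)\big)$.

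A statement of negligibility which holds for all families is automatically uniform over any set of choices that obey common bounds. Indeed, we may take a nearly worst choice for each $T$. We use this without comment when we average or sum.

Write $\ell=\ell_{e_1}$, and fix $\xi_f$ with $W_f(\xi_f)\neq0$.

\begin{lem}\label{exist}
There are a localized family $\eta$, a small family $g_0$, and a constant $C_0$ such that $|\ell(g_0(\eta\otimes\xi_f))|\geq T^{-C_0}$ for large $T$.
\end{lem}

\begin{proof}
Realize $\Pi_\infty$ as a principal series, and let $w_0$ be the long Weyl element. Let $\phi\geq0$ be a nonzero smooth function of compact support on the strictly upper triangular matrices. Let $\eta$ be supported in $B_5w_0N_5$, with
\[
\eta(w_0(1+u))=\phi(T^{1/2}u)\,e^{2\pi iT\tr(\beta u)}.
\]
In the coordinate $u$, an element $X\in\fg$ acts as a first order operator with polynomial coefficients. Its vector field at $u=0$ is the strictly upper triangular part of $X$. The derivative of the phase $\tr(\beta u)$ along this field is therefore $\tr(\beta X)+O(|u|)$. So, in the variable $T^{1/2}u$, the operator $X^\circ$ acts on the amplitude $\phi$ as $T^{1/2}$ times a differential operator whose coefficients, with all their derivatives, are bounded on compact sets. Thus the $C^m$-norm of $X_1^\circ\cdots X_n^\circ\eta$ is $O(T^{m+n/2})$, and $\eta$ is localized.

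Let $d=\diag(T^4,T^3,T^2,T,1)\in G(\BQ)$. On functions supported in the open cell, $W_\infty$ is a nonzero multiple of the Jacquet integral \cite[Chapter 15]{W92}. Conjugation by $d$ turns the character in this integral into the phase of $\eta$. So $|W_\infty(d\eta)|$ is a nonzero constant times a fixed power of $T$. Put $\xi'=\eta\otimes d_f^{-1}\xi_f$. Since $d$ fixes the line $\BQ e_1$, \eqref{whit} gives
\[
W_\infty(d\eta)W_f(\xi_f)=W(d\xi')=\int_{[N_5]}\ell(n\xi')\,\psi(dnd^{-1})^{-1}dn.
\]
We integrate over the fundamental domain in which $n_{ij}\in T^{i-j}([0,1)\times\widehat\BZ)$. Its elements are small. So $g_0=nd_f^{-1}$ has the required property for a suitable $n$.
\end{proof}

The following proposition is the heart of the matter.

\begin{prop}\label{key}
Let $x\in V$ be a polynomial family with $x\to e_1$. Then $\ell_x-\ell_{e_1}$ is negligible.
\end{prop}

We postpone its proof to Section 6, and first deduce the converse theorem.

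\textbf{Proof of Theorem \ref{conv}}.
Let $\CX=G(\BQ)\BR_+\bs G(\BA)$, and let $R$ denote right translation on $\CX$. Let $\xi=\eta\otimes\xi_f$ and $g_0$ be as in Lemma \ref{exist}.

\textbf{First step.} We construct an approximate automorphic form. Suppose that $g,g'$ are small families with the same image in $\CX$. Then $g'=\gamma zg$ with $\gamma\in G(\BQ)$ and $z\in\BR_+$. Here $\|\gamma_f\|\leq T^{O(1)}$ and $z\gamma_\infty=1+O(T^{-1})$. By the product formula for $\det\gamma$, we have $z^{\pm1}\leq T^{O(1)}$. So $\gamma$ is polynomial, and the line through $\gamma^{-1}e_1$ tends to the line through $e_1$. By \eqref{equiv} and Proposition \ref{key},
\begin{equation}\label{inv}
\ell(g'\xi')-\ell(g\xi')\ \text{ is negligible for every test family }\xi'.
\end{equation}

Each $y\in\CX$ has a representative $(h,\kappa)\in G(\BR)\times G(\widehat\BZ)$ with $|\det h|=1$. Let $\hgt(y)$ be the infimum of $\|h\|$ over these. Approximate $h^{-1}$ by a rational matrix whose denominator has size $T\|h\|$, and multiply $(h,\kappa)$ by this matrix. We obtain a measurable choice of representative $s(y)\in G(\BA)$ with
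\[
s(y)_\infty=1+O(T^{-1}),\qquad\|s(y)_f\|\ll(T\hgt(y))^C.
\]
Fix a large constant $A$. Define
\[
J(y)=\ell(s(y)\xi)\ \text{ if }\hgt(y)\leq T^A,\qquad J(y)=0\ \text{ otherwise}.
\]
By \eqref{mod}, $\|J\|_\infty\ll T^{C_1(A+1)}$, with $C_1$ an integer independent of $A$.

Let $f=f_\infty\otimes f_f\in C_c^\infty(G(\BA))$, with $f_f$ fixed, $f_\infty$ supported in $1+O(T^{-1})$, and $\|f_\infty\|_1\leq T^{O(1)}$. Let $g$ be a small family whose image $y$ satisfies $\hgt(y)\leq T^{A-1}$. For $g_1$ in the support of $f$, both $gg_1$ and $s(yg_1)$ are small representatives of $yg_1$, and $\hgt(yg_1)\leq T^A$. By \eqref{inv},
\begin{equation}\label{conv1}
R(f)J(y)-\ell(g\,\Pi(f)\xi)\ \text{ is negligible}.
\end{equation}

\textbf{Second step.} We show that some cuspidal representation $\pi$ has $\pi_f\cong\Pi_f$ and has the infinitesimal character of $\Pi_\infty$. Suppose that there is none.

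Let $Z_1,\dots,Z_5$ generate the center of the enveloping algebra of $\fg$, normalized to act by $0$ on $\Pi_\infty$. Let $K\subset G(\BA_f)$ be a factorizable compact open subgroup which fixes $\xi_f$. For a cuspidal $\pi$ on $\CX$ put $\delta(\pi)=\sum_j|\pi(Z_j)|^2$. Only finitely many $\pi$ have $\pi_f^K\neq0$ and $\delta(\pi)\leq1$. Indeed, a bound on the infinitesimal character leaves finitely many possible lowest $\mathrm{O}(5)$-types, and the Casimir operator has discrete spectrum on cusp forms of given level and type.

By the density theorem for simple modules, there is $t\in C_c^\infty(K\bs G(\BA_f)/K)$ which acts as the identity on $\Pi_f^K$ and kills each of these finitely many $\pi_f$ not isomorphic to $\Pi_f$. Our supposition then gives $c>0$ such that
\begin{equation}\label{gap}
\pi_f(t)\neq0\ \Longrightarrow\ \delta(\pi)\geq c.
\end{equation}
We may multiply $t$ by the Bernstein idempotent of the supercuspidal representation $\Pi_{p_0}$. Then every operator $R(f_\infty\otimes t)$ has cuspidal image, and its kernel is rapidly decreasing \cite[Section I.2]{MW95}. That is, for each $k$ there is $m$ such that the kernel is
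\begin{equation}\label{decay}
O\big(\|f_\infty\|_{C^m}\hgt(y)^{-k}\big)
\end{equation}
at $(y,y')$, uniformly for $f_\infty$ supported in a fixed compact set.

Let $f_\infty$ be a standard approximate identity at scale $T^{-b}$, and put $f=f_\infty\otimes t$. By \eqref{mod} and Lemma \ref{exist}, we can fix $b\geq1$, independent of $A$, so large that
\begin{equation}\label{lower}
|\ell(g_0\,\Pi(f*f)\xi)|\geq\tfrac12T^{-C_0}
\end{equation}
for large $T$. Put $u=R(f)J$, a smooth cuspidal function. We have $Z_ju=R(f_j)J$, where $f_j=(Z_j*f_\infty)\otimes t$ and $\Pi(f_j)=0$. By \eqref{conv1}, $Z_ju$ is negligible on the set $\hgt(y)\leq T^{A-1}$. Off this set we use \eqref{decay} with $k=C_1+1$. It gives
\[
|Z_ju(y)|\ll T^{C}\,T^{-(A-1)(C_1+1)}\,T^{C_1(A+1)}=T^{C_2-A},
\]
with $C$ and $C_2$ independent of $A$. By \eqref{gap},
\[
c\|u\|_2^2\leq\sum_j\|Z_ju\|_2^2\ll T^{2(C_2-A)}.
\]
Using \eqref{decay} with $k=0$, we get $\|R(f)u\|_\infty\ll T^{C_3-A}$, with $C_3$ independent of $A$.

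On the other hand, $R(f)u=R(f*f)J$. For large $A$ the image of $g_0$ has height at most $T^{A-1}$. So \eqref{conv1} and \eqref{lower} give $|R(f)u(g_0)|\gg T^{-C_0}$. This is a contradiction once $A>C_0+C_3$.

\textbf{Third step.} Let $\pi$ be as in the second step. Write $\Pi_\infty=\boxplus_j\,\mathrm{sgn}^{\epsilon_j}|\cdot|^{it_j}$ with $\epsilon_j\in\{0,1\}$. The infinitesimal character of $\pi_\infty$ is purely imaginary, so its parameter has no irreducible summand of dimension $2$. Hence $\pi_\infty=\boxplus_j\,\mathrm{sgn}^{\epsilon'_j}|\cdot|^{it_j}$. Since $\pi_f\cong\Pi_f$, the functional equations of $L(s,\pi)$ and $L(s,\Pi)$ give
\[
\gamma(s,\pi_\infty,\psi_\infty)=\gamma(s,\Pi_\infty,\psi_\infty).
\]
For real $t_0$, the order of vanishing of the right side at $s=-it_0$ is the number of $j$ with $t_j=t_0$ and $\epsilon_j=0$. The same holds on the left with $\epsilon'_j$. So $\pi_\infty\cong\Pi_\infty$, and $\Pi\cong\pi$. \qed

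It remains to establish Proposition \ref{key}.

\section{Proof of Proposition \ref{key}}

We say that a family $\Lambda$ of functionals on $\Pi$ is \emph{tame} if for each $\xi_f$ there are $C$ and $\CS$ with
\[
|\Lambda(\eta\otimes g\xi_f)|\leq T^C\|g\|^C\,\CS(\eta)
\]
for all $\eta\in\Pi_\infty$ and $g\in G(\BA_f)$. By \eqref{mod}, $\ell_x$ and $\ell_\lambda$ are tame when $x$ and $\lambda$ are polynomial.

For rational subspaces $D\subset D'$ of $V$, let $U(D,D')$ be the abelian unipotent group $1+\Hom(V/D',D)$. It fixes the vectors in $D'$ and the covectors which vanish on $D$. If $\Lambda$ is invariant under the rational points of $U=U(D,D')$, its Fourier coefficients are
\[
\Lambda_\theta(\xi)=\int_{[U]}\Lambda((1+X)\xi)\,\psi(-\tr\theta X)\,dX,\qquad\theta\in\Hom(D,V/D').
\]
Suppose that $D\subset D'$ are polynomial families with limits $D_0\subset D_0'$. We call a polynomial family $\theta$ \emph{resonant} if $\theta/T$ tends to the map $D_0\to V_\BR/D'_0$ induced by $\beta$.

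\begin{lem}\label{fourier}
In this situation, suppose that $\Lambda$ is tame. Then every family $\Lambda_\theta$ is tame.
\begin{enumerate}
\item If $\Lambda$ is negligible, so is every family $\Lambda_\theta$.
\item If $\Lambda_\theta$ is negligible for every resonant $\theta$, then $\Lambda$ is negligible.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a polynomial basis $X_1,\dots,X_r$ of $\Hom(V/D',D)$ which tends to a basis of the limit space. In these coordinates, a fundamental domain for $[U]$ is $\big(T^{-1}([0,1)\times\widehat\BZ)\big)^r$. Its elements are small. This gives (1), and shows that $\Lambda_\theta$ is tame uniformly in $\theta$.

Let $\xi$ be a test family, and put $\theta_j=\tr(\theta X_j)$. There is an integer $M\leq T^{O(1)}$ such that $\Lambda_\theta(\xi)=0$ unless all $\theta_j\in M^{-1}\BZ$, and $\Lambda(\xi)=\sum_\theta\Lambda_\theta(\xi)$. Put $d(\theta)=\max_j|\theta_j-T\tr(\beta X_j)|$. Since $\Lambda_\theta(X_j\xi)=2\pi i\theta_j\Lambda_\theta(\xi)$, the bound \eqref{loc} gives
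\[
|\Lambda_\theta(\xi)|\ll_nT^{C+n/2}\,d(\theta)^{-n}
\]
for all $n$, with $C$ independent of $n$. So the terms with $d(\theta)>T^{3/4}$ have a negligible sum. There are $T^{O(1)}$ other terms, and any family chosen among them is resonant. This proves (2).
\end{proof}

For $y\in V_\BR$ and $\nu\in V_\BR^*$ define the polynomial
\[
P_{\nu,y}(z)=z^5\,\nu\big((z-\beta)^{-1}y\big)=\sum_{j=0}^4\nu(\beta^jy)z^{4-j}.
\]
We call $(\nu,y)$ \emph{elliptic} if $P_{\nu,y}$ has degree $2$ and has no real root. In that case $\nu(y)=\nu(\beta y)=0$ and $\nu(\beta^2y)\neq0$, so $y,\beta y,\beta^2y$ are linearly independent.

The next lemma is the only place where the twisted $L$-functions are used.

\begin{lem}\label{ell}
Let $\nu\in V^*$ and $y,y_2\in V$ be polynomial families with $\nu(y)=\nu(y_2)=0$. Suppose that $(\nu,y)$ tends to an elliptic pair $(\nu_0,y_0)$, and that $y_2/T\to\beta y_0$. Then the Fourier coefficient $\Lambda$ of $\ell_\nu-\ell_y$ along $U(\langle y\rangle,\langle y\rangle)$, at the map $y\mapsto y_2$, is negligible.
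\end{lem}

\begin{proof}
The group $U(\langle y_2\rangle,\langle y,y_2\rangle)$ fixes $y$, $y_2$ and $\nu$. So $\Lambda$ is invariant under its rational points. By Lemma \ref{fourier}, it suffices to treat the coefficient $\Lambda'$ of $\Lambda$ at a resonant map $y_2\mapsto y_3$. We may choose the polynomial representative $y_3\in V$ so that $y_3/T^2\to\beta^2y_0$. Then $\nu(y_3)\neq0$ for large $T$.

Choose polynomial families $v,v'\in\ker\nu$ with limits $v_0,v_0'$ such that $y_0,\beta y_0,v_0,v_0'$ is a basis of $\ker\nu_0$. Let $\gamma\in G(\BQ)$ send $y,y_2,y_3,v,v'$ to $e_1,\dots,e_5$. It is polynomial, and $\nu$ is a multiple of $e_3^*\gamma$. By \eqref{equiv},
\[
\Lambda'(\xi)=\Delta(\gamma\xi)=\Delta_{\gamma\xi}(1).
\]

Let $H,X_+,X_-$ be the standard basis of $\mathfrak{sl}_2$ acting on $\langle v,v'\rangle$, extended by zero on $\langle y,y_2,y_3\rangle$. These are convergent families in $\fg$. Put
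\begin{align*}
\Omega&=H^2+2X_+X_-+2X_-X_+,\\
\varrho&=-4\pi^2T^2\big(\tr(\beta H)^2+4\tr(\beta X_+)\tr(\beta X_-)\big).
\end{align*}
Write $\beta$ in the basis $y_0,\beta y_0,\beta^2y_0,v_0,v_0'$, and let $\beta'$ be its lower right $2\times2$ block. Its first two columns are $e_2$ and $e_3$, and $\nu_0$ is $\nu_0(\beta^2y_0)$ times the third coordinate. Cramer's rule gives
\[
P_{\nu_0,y_0}(z)=\nu_0(\beta^2y_0)\det(z-\beta').
\]
The bracket in $\varrho$ tends to the discriminant of $\det(z-\beta')$, which is negative by ellipticity. Hence $\varrho\sim cT^2$ with $c>0$.

Now $\Omega-\varrho$ is a sum of terms $O(1)X^\circ X'^\circ$ and $O(T)X^\circ$, with $X,X'$ bounded. Let $\xi$ be a test family. By \eqref{loc} and Lemma \ref{rs}(1),
\begin{equation}\label{up}
\|\Delta_{\gamma(\Omega-\varrho)^n\xi}\|_2\ll_nT^{C+3n/2},
\end{equation}
with $C$ independent of $n$. The norm is that of $L^2(\GL_2(\BQ)\bs\GL_2(\BA)^1)$.

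We have $\Delta_{\gamma\Omega\xi}=\Omega_0\Delta_{\gamma\xi}$, where $\Omega_0$ is the Casimir operator of $\mathrm{SL}_2(\BR)$ in the same normalization. It acts by $k(k-2)$ on the discrete series of weight $k$, and by a number $\leq0$ on every other irreducible unitary representation. The discrete series occur only in the cuspidal spectrum. By Lemma \ref{rs}(2), $\Delta_{\gamma\xi}$ therefore lies in the spectral subspace where $\Omega_0\leq k_0^2$. With \eqref{up} this gives
\[
\|\Delta_{\gamma\xi}\|_2\leq(\varrho-k_0^2)^{-n}\,\|(\Omega_0-\varrho)^n\Delta_{\gamma\xi}\|_2\ll_nT^{C-n/2}.
\]
So $\|\Delta_{\gamma\xi}\|_2$ is negligible.

The derivatives of $\Delta_{\gamma\xi}$ along $\mathfrak{sl}_2$ are obtained by applying $H,X_\pm$ to $\xi$. This produces test families, so these derivatives also have negligible $L^2$-norm. Finally, $\Delta_{\gamma\xi}$ is right invariant under a principal congruence subgroup of level $T^{O(1)}$. By the Sobolev inequality, $|\Delta_{\gamma\xi}(1)|$ is at most $T^{O(1)}$ times the sum of the $L^2$-norms of the derivatives of order at most $2$. Hence it is negligible.
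\end{proof}

Identify $V_\BR$ with the ring $\BR[z]/(z^5)$ by $e_i=z^{i-1}$, so that $\beta$ is multiplication by $z$. For $p$ in this ring, let $\nu_p(y)$ be the coefficient of $z^4$ in $py$. Every covector has this form, and
\begin{equation}\label{prod}
P_{\nu_p,y}=py\bmod z^5.
\end{equation}

\begin{lem}\label{edge}
Let $\lambda\in V^*$ and $x\in V$ be polynomial families with $\lambda(x)=0$. Suppose that they have limits $\lambda_0,x_0$ with $P_{\lambda_0,x_0}=1+\varepsilon z^3$, where $\varepsilon=\pm1$. Then $\ell_\lambda-\ell_x$ is negligible.
\end{lem}

\begin{proof}
\textbf{First step.} We construct three elliptic pairs. Write $\lambda_0=\nu_p$. By \eqref{prod}, $px_0=1+\varepsilon z^3$, so $p$ and $x_0$ are units. The quartic
\[
1+\varepsilon z+z^2+\varepsilon z^3+z^4
\]
has no real root. Factor it as $q_1q_2$ with $q_1,q_2$ real quadratics, and put $q_3=1+\varepsilon z+z^2$. None of the $q_i$ has a real root, and
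\[
(1+\varepsilon z^3)q_3=q_1q_2+\varepsilon z^5.
\]
Put $b_0=q_1/p$ and $\mu_0=\nu_{q_2/x_0}$. By \eqref{prod},
\[
P_{\lambda_0,b_0}=q_1,\qquad P_{\mu_0,x_0}=q_2,\qquad P_{\mu_0,b_0}=q_3.
\]
So these three pairs are elliptic. In particular $\lambda_0$ vanishes on $b_0,\beta b_0$, and $\mu_0$ vanishes on $x_0,\beta x_0,b_0,\beta b_0$. These four vectors are linearly independent, because $1+\varepsilon z^3$ and $q_1$ are coprime. Note also that $\lambda_0(\beta x_0)=\varepsilon\neq0$.

\textbf{Second step.} We expand along a plane. Choose a polynomial family $b'\in\ker\lambda$ with $b'\to b_0$, and let $D=\langle x,b'\rangle$. The group $U(D,D)$ fixes $x$ and $\lambda$. By Lemma \ref{fourier}, it suffices to show that $(\ell_\lambda-\ell_x)_\theta$ is negligible for each resonant $\theta:D\to V/D$.

For large $T$, the map $\theta$ is injective and $\lambda(\theta x)\neq0$. Let $\mu$ be a covector which vanishes on $D$ and on $\theta D$. We can choose it polynomial, with $\mu\to\mu_0$. Put
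\[
b=b'-\frac{\lambda(\theta b')}{\lambda(\theta x)}\,x.
\]
Then $b\in D$ is polynomial, $\lambda(\theta b)=0$, and $b\to b_0$. The group $U(D,D)$ also fixes $b$ and $\mu$, and
\[
(\ell_\lambda-\ell_x)_\theta=(\ell_\lambda-\ell_b)_\theta-(\ell_\mu-\ell_b)_\theta+(\ell_\mu-\ell_x)_\theta.
\]
Each term on the right has the form $(\ell_\nu-\ell_y)_\theta$. In each, $y\in D$, the covector $\nu$ vanishes on $D$ and on $\theta y$, and $(\nu,y)$ tends to an elliptic pair $(\nu_0,y_0)$.

\textbf{Third step.} We show that such a term is negligible. The group $U(\langle y\rangle,D)$ is contained both in $U(D,D)$ and in $U(\langle y\rangle,\langle y\rangle)$. Let $\Lambda$ be the Fourier coefficient of $\ell_\nu-\ell_y$ along $U(\langle y\rangle,D)$ at the map $y\mapsto\theta y$. It is tame, and it is invariant under the rational points of both larger groups.

Consider the coefficient of $\Lambda$ along $U(\langle y\rangle,\langle y\rangle)$ at a resonant map $y\mapsto y_2$, with the representative chosen so that $y_2/T\to\beta y_0$. It vanishes unless $y_2\equiv\theta y\bmod D$. For those $T$ where this congruence holds, we have $\nu(y_2)=0$, and the coefficient equals that of $\ell_\nu-\ell_y$. It is then negligible by Lemma \ref{ell}. By Lemma \ref{fourier}(2), $\Lambda$ is negligible. Since $(\ell_\nu-\ell_y)_\theta$ is the coefficient of $\Lambda$ along $U(D,D)$ at $\theta$, it is negligible by Lemma \ref{fourier}(1).
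\end{proof}

\textbf{Proof of Proposition \ref{key}}.
Let $\lambda_0=\nu_{1+z^3}$, and let $x_1=e_1-2e_4$, which corresponds to $1-2z^3$. By \eqref{prod},
\[
P_{\lambda_0,e_1}=1+z^3,\qquad P_{\lambda_0,x_1}=1-z^3.
\]
In particular $\lambda_0$ vanishes on the independent vectors $e_1$ and $x_1$. Since $x\to e_1$, there is a polynomial family $\lambda\to\lambda_0$ which vanishes on $x$ and $x_1$. By Lemma \ref{edge}, both $\ell_\lambda-\ell_x$ and $\ell_\lambda-\ell_{x_1}$ are negligible. So $\ell_x-\ell_{x_1}$ is negligible. The same applies to the constant family $e_1$ in place of $x$. Hence $\ell_x-\ell_{e_1}$ is negligible. \qed

\begin{thebibliography}{JPSS83}

\bibitem[AC89]{AC89} J. Arthur and L. Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120, Princeton, 1989.

\bibitem[Be84]{Be84} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$ (non-archimedean case)}, Lecture Notes in Math. 1041, Springer, 1984.

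\bibitem[B17]{B17} A. R. Booker, \emph{A note on Maass forms of icosahedral type}, arXiv:1712.06876.

\bibitem[C13]{C13} F. Calegari, \emph{The Artin conjecture for some $S_5$-extensions}, Math. Ann. 356 (2013).

\bibitem[Ca86]{Ca86} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[Ch19]{Ch19} J. Chai, \emph{Bessel functions and local converse conjecture of Jacquet}, J. Eur. Math. Soc. 21 (2019).

\bibitem[CNT23]{CNT23} L. Clozel, J. Newton and J. A. Thorne, \emph{Non-abelian base change for symmetric power liftings of holomorphic modular forms}, arXiv:2312.01774.

\bibitem[CPS94]{CPS94} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$}, Publ. Math. IH\'ES 79 (1994), 157--214.

\bibitem[CPS99]{CPS99} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Converse theorems for $\GL_n$, II}, J. Reine Angew. Math. 507 (1999), 165--188.

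\bibitem[CPS02]{CPS02} J. W. Cogdell and I. I. Piatetski-Shapiro, \emph{Converse theorems, functoriality, and applications to number theory}, Proc. ICM 2002, Vol. II, 119--128.

\bibitem[D15]{D15} L. Dieulefait, \emph{Automorphy of $\mathrm{Symm}^5(\GL(2))$ and base change}, J. Math. Pures Appl. 104 (2015); arXiv:1208.3946.

\bibitem[GJ78]{GJ78} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. 11 (1978).

\bibitem[GS01]{GS01} S. Gelbart and F. Shahidi, \emph{Boundedness of automorphic $L$-functions in vertical strips}, J. Amer. Math. Soc. 14 (2001).

\bibitem[G12]{G12} J. R. Getz, \emph{An approach to nonsolvable base change and descent}, J. Ramanujan Math. Soc. 27 (2012); arXiv:1701.01766.

\bibitem[GRS11]{GRS11} D. Ginzburg, S. Rallis and D. Soudry, \emph{The descent map from automorphic representations of $\GL(n)$ to classical groups}, World Scientific, 2011.

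\bibitem[HT01]{HT01} M. Harris and R. Taylor, \emph{The geometry and cohomology of some simple Shimura varieties}, Ann. of Math. Stud. 151, Princeton, 2001.

\bibitem[H00]{H00} G. Henniart, \emph{Une preuve simple des conjectures de Langlands pour $\GL(n)$ sur un corps $p$-adique}, Invent. Math. 139 (2000).

\bibitem[J09]{J09} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. 489, Amer. Math. Soc., 2009.

\bibitem[JL18]{JL18} H. Jacquet and B. Liu, \emph{On the local converse theorem for $p$-adic $\GL_n$}, Amer. J. Math. 140 (2018); arXiv:1601.03656.

\bibitem[JPSS79]{JPSS79} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Automorphic forms on $\GL(3)$, I, II}, Ann. of Math. 109 (1979), 169--258.

\bibitem[JPSS81]{JPSS81} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Rel\`evement cubique non normal}, C. R. Acad. Sci. Paris 292 (1981).

\bibitem[JPSS83]{JPSS83} H. Jacquet, I. I. Piatetski-Shapiro and J. Shalika, \emph{Rankin--Selberg convolutions}, Amer. J. Math. 105 (1983).

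\bibitem[JS81]{JS81} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations, I, II}, Amer. J. Math. 103 (1981).

\bibitem[KW09]{KW09} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture, I, II}, Invent. Math. 178 (2009).

\bibitem[K03]{K03} H. Kim, \emph{Functoriality for the exterior square of $\GL_4$ and the symmetric fourth of $\GL_2$}, J. Amer. Math. Soc. 16 (2003).

\bibitem[K04]{K04} H. Kim, \emph{An example of non-normal quintic automorphic induction and modularity of symmetric powers of cusp forms of icosahedral type}, Invent. Math. 156 (2004).

\bibitem[L79]{L79} R. P. Langlands, \emph{On the notion of an automorphic representation}, Proc. Sympos. Pure Math. 33, Part 1, Amer. Math. Soc., 1979.

\bibitem[L80]{L80} R. P. Langlands, \emph{Base change for $\GL(2)$}, Ann. of Math. Stud. 96, Princeton, 1980.

\bibitem[MW95]{MW95} C. M{\oe}glin and J.-L. Waldspurger, \emph{Spectral decomposition and Eisenstein series}, Cambridge Univ. Press, 1995.

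\bibitem[NV21]{NV21} P. D. Nelson and A. Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. 226 (2021).

\bibitem[R00]{R00} D. Ramakrishnan, \emph{Modularity of the Rankin--Selberg $L$-series, and multiplicity one for $\mathrm{SL}(2)$}, Ann. of Math. 152 (2000).

\bibitem[R14]{R14} D. Ramakrishnan, \emph{An exercise concerning the selfdual cusp forms on $\GL(3)$}, Indian J. Pure Appl. Math. 45 (2014).

\bibitem[S81]{S81} F. Shahidi, \emph{On certain $L$-functions}, Amer. J. Math. 103 (1981).

\bibitem[S97]{S97} F. Shahidi, \emph{On non-vanishing of twisted symmetric and exterior square $L$-functions for $\GL(n)$}, Pacific J. Math. 181 (1997).

\bibitem[T89]{T89} R. Taylor, \emph{On Galois representations associated to Hilbert modular forms}, Invent. Math. 98 (1989).

\bibitem[V86]{V86} D. Vogan, \emph{The unitary dual of $\GL(n)$ over an archimedean field}, Invent. Math. 83 (1986).

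\bibitem[W92]{W92} N. Wallach, \emph{Real reductive groups II}, Academic Press, 1992.

\end{thebibliography}

\end{document}
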